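# Diagonalizing Sparse Matrices Faster than Matrix Multiplication

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized algorithm that computes all eigenvalues and eigenvectors of an arbitrary $n\times n$ matrix with at most $\nu\ge n$ nonzero entries, to backward error $\varepsilon$, in $n^2\nu^{(\omega-2)/(\omega-1)}\operatorname{polylog}(n/\varepsilon)$ bit operations. No assumption is made on symmetry, conditioning, eigenvalue gaps or sparsity pattern. The best previous bound was the dense bound $\widetilde O(n^\omega)$, even for the eigenvalues alone of a real symmetric matrix with $O(n)$ nonzero entries.

## 1. Introduction

Put $\ell=\log(n/\varepsilon)$, and let $\widetilde O$ hide a fixed power of $\ell$. Let $\omega\in(2,3]$ be any constant strictly larger than the exponent of matrix multiplication. One may take $\omega=2.371339$ [1] or, by the recent preprint [11], any $\omega>9/4$.

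Can a sparse matrix be diagonalized to high accuracy in asymptotically fewer bit operations than a dense one?

### Previous results

* **Dense matrices.** Banks, Garza-Vargas, Kulkarni and Srivastava [2] diagonalize any matrix in $\widetilde O(n^\omega)$ bit operations. For Hermitian matrices, Shah [13] reduced the precision needed, and Sobczyk [15] gave deterministic algorithms. Colbrook [4] recently obtained deterministic regularization and logarithmic precision for non-Hermitian problems. None of these lowers the exponent $\omega$.
* **Banded matrices.** Sobczyk [15] computes the eigenvalues of a Hermitian matrix of bandwidth $d$ in $\widetilde O(n^2d^{\omega-2})$ bit operations. A sparse matrix can have bandwidth $\Omega(n)$ in every ordering.
* **Sparse linear systems.** Building on Eberly et al. [7], Peng and Vempala [12] broke the $n^\omega$ barrier for one polynomially conditioned system. Nie [10] improved their bound to $\widetilde O(n^2\nu^{(\omega-2)/(\omega-1)})$, and Kelner [8] recently reached $\widetilde O(n\nu)$. Even with Kelner's solver, one solve per eigenpair costs $\widetilde O(n^2\nu)$, which is cubic or worse.

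To my knowledge, no bound below $n^\omega$ was known for computing all eigenvalues of a general sparse symmetric matrix to arbitrary inverse-polynomial accuracy.

### New result

**Theorem 1.** Let $A\in\mathbb C^{n\times n}$ have $\|A\|\le1$ and at most $\nu$ nonzero entries, where $\nu\ge n$. Let $0<\varepsilon<1/2$. There is a randomized algorithm that uses
$$\widetilde O\big(n^2\,\nu^{(\omega-2)/(\omega-1)}\big)$$
bit operations and, with probability $1-O(1/n)$, does the following.

1. It outputs explicit matrices $X,Y$ and a diagonal $D$ with
$$\|A-XDX^{-1}\|\le\varepsilon,\qquad \|Y-X^{-1}\|\le\varepsilon,\qquad \log\kappa(X)=O(\ell\log n).$$
2. If $A$ is Hermitian, it outputs $X$ and a real diagonal $D$ with $\|A-XDX^*\|\le\varepsilon$ and $\|X^*X-I\|\le\varepsilon$. The sorted entries of $D$ are within $\varepsilon$ of the sorted eigenvalues of $A$.

This is a polynomial improvement over $n^\omega$ whenever $\nu\le n^{\omega-1-\Omega(1)}$. For $\nu=\widetilde O(n)$ and $\varepsilon=n^{-O(1)}$ the comparison is:

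| Multiplication bound | Previous | Theorem 1 |
|---|---|---|
| [1] | $n^{2.3714}$ | $n^{2.2708}$ |
| [11] | $n^{2.25+o(1)}$ | $n^{2.2+o(1)}$ |

Part 2, applied to $\left(\begin{smallmatrix}0&A\\A^*&0\end{smallmatrix}\right)$, also gives all singular values of any sparse matrix to additive error $\varepsilon$.

### The idea

Our method has parallels with Sobczyk's analysis [15] of the multipole-accelerated Gu–Eisenstat eigensolver. There, a tiny perturbation separates the poles of the secular function $\sum_j z_j^2/(d_j-\lambda)$. A dyadic tree of logarithmic depth then divides the poles into near and far ones, and the far ones are captured by an expansion of logarithmic order. All evaluations in a round are made in one batch.

We work with the matrix-valued secular function
$$(z-B)^{-1}V=\sum_i\frac{v_i\,b_i^T}{z-\lambda_i},$$
where $B$ is a shifted perturbation of $A$ and $V$ is a thin random matrix. The poles are now the unknowns. A short quadrature rule cancels the far poles and leaves a small dense eigenproblem for the near ones (Section 5). The batched evaluation has to be done without knowing the poles. We obtain it from one block Krylov relation and an interpolation step (Sections 3 and 4).

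Several ingredients are borrowed. Quadrature filters come from contour-integral eigensolvers (Sakurai–Sugiura, Polizzi, Beyn), and are combined with subdivision in [16]. Trading Krylov depth against precision is the idea of [12].

## 2. Tools and a reduction

Entries of $A$ are given in binary. Random variables are ideal uniform or Gaussian numbers, of which the algorithm generates only the digits it uses. The algorithm is stopped if it exceeds its time bound. Norms are spectral norms, $\sigma_r$ is the $r$-th largest singular value, and $M^+$ is the pseudoinverse.

We use five known results. In the first three, $L\ge\log p$.

**(F1)** [6] Two $p\times p$ matrices of norm at most $2^L$ can be multiplied to error $2^{-L}$ in $p^\omega L\operatorname{polylog}(pL)$ bit operations. The same holds for inversion when the inverse also has norm at most $2^L$.

**(F2)** [2] Given a $p\times p$ matrix $W$ of norm at most $2^L$, one can find $X$ and a diagonal $D$ with $\|W-XDX^{-1}\|\le2^{-L}$ and $\kappa(X)\le 2^{O(L)}$ in $p^\omega\operatorname{poly}(L)$ bit operations. Checking the output and repeating makes the failure probability $2^{-L}$.

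**(F3)** (Kirrinnis; see [9, Theorem 9].) A polynomial of degree $p$ with coefficients bounded by $2^L$ can be evaluated to error $2^{-L}$ at $p$ points of modulus $O(1)$ in $p(L+p)\operatorname{polylog}(pL)$ bit operations.

**(F4)** [14, Theorem 1.1] Let the entries of $E$ be independent, each a standard complex Gaussian with probability $\varrho$ and zero otherwise. Suppose
$$[\log n\cdot\log(2\|M\|+n)]^3/n\le\varrho\le n^{-1/2},$$
and put $K=\lceil 3\log n/(2\log(n\varrho))\rceil$. With probability $1-O(n^{-K})$, the eigenvector condition number and the inverse minimum eigenvalue gap of $M+E$ are at most $(2\|M\|+n)^{15K}$.

**(F5)** (Minami's estimate, in the form of [5].) Let $A$ be Hermitian, and let $E$ be diagonal with independent entries uniform on $[0,\delta]$. An interval of length $\gamma$ contains at least two eigenvalues of $A+E$ with probability $O((n\gamma/\delta)^2)$.

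For $\alpha>0$, define the regularized inverse $M^{(\alpha)}=(M^*M+\alpha^2I)^{-1}M^*$. It is the lower left block of the inverse of
$$\begin{pmatrix}\alpha I&M\\-M^*&\alpha I\end{pmatrix},\tag{1}$$
a matrix whose Hermitian part is $\alpha I$. Hence
$$\|M^{(\alpha)}\|\le\alpha^{-1},\qquad \|M^{(\alpha)}-M'^{(\alpha)}\|\le\alpha^{-2}\|M-M'\|.\tag{2}$$
If $\sigma$ is the least nonzero singular value of $M$, the singular value decomposition gives
$$\|M^{(\alpha)}M\|\le1,\qquad\|M(I-M^{(\alpha)}M)\|\le\alpha,\qquad\|M^{(\alpha)}-M^+\|\le\alpha^2/\sigma^3.\tag{3}$$

The core of the paper is the following statement.

**Proposition 2.** Let $n\le\nu<n^{\omega-1}$. Let $B$ have $\widetilde O(\nu)$ nonzero entries and satisfy $\|B-7I\|\le2$. Suppose $B=S\operatorname{diag}(\lambda_i)S^{-1}$, where $S$ has unit columns $v_i$. Suppose we are given $\Gamma\ge n$ with $\log\Gamma=\widetilde O(1)$ such that
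$$\|S\|,\|S^{-1}\|\le\Gamma,\qquad|\lambda_i-\lambda_j|\ge1/\Gamma\quad(i\ne j).$$
Then all $\lambda_i$, and all $v_i$ up to phase, can be computed to error $\Gamma^{-10}$ within the time and probability bounds of Theorem 1.

**Proof of Theorem 1 from Proposition 2.** If $\nu\ge n^{\omega-1}$, or $\ell>n^{1/7}$, or $n$ is bounded, the dense algorithms [2, 13] already meet the bound. Assume otherwise.

For part 1, take $B=A+7I+\delta E$ with $\delta=\varepsilon/(4n^2)$. Here $E$ is as in (F4), with $M=A/\delta$ and $\varrho=[\log n\cdot\log(2/\delta+n)]^3/n$. With probability $1-O(1/n)$, we have $\|\delta E\|\le\varepsilon/4$ and $E$ has $\widetilde O(n)$ nonzero entries. With the same probability, both $B$ and $B^T$ satisfy the hypotheses of Proposition 2 for an explicit $\Gamma\ge n/\varepsilon$ with $\log\Gamma=O(\ell\log n)$.

Let $X$ hold the computed eigenvectors of $B$, and let $D+7I$ hold the computed eigenvalues. Absorbing phases into $S$, we have $\|X-S\|\le\sqrt n\,\Gamma^{-10}$. Therefore $\|X^{-1}-S^{-1}\|$ and $\|B-X(D+7I)X^{-1}\|$ are $O(\Gamma^{-7})$.

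To obtain $Y$, apply the proposition to $B^T$ and match eigenvalues. If $w_i$ is a unit eigenvector of $B^T$ for $\lambda_i$, then row $i$ of $S^{-1}$ is $w_i^T/(w_i^Tv_i)$, and $|w_i^Tv_i|\ge1/\Gamma$. This gives $S^{-1}$ to error $O(\Gamma^{-7})$.

For part 2, take $B=A+7I+E$, with $E$ as in (F5) and $\delta=\varepsilon/4$. Cover $[5,9]$ by $O(1/\gamma)$ overlapping intervals of length $2\gamma$. The minimum gap is below $\gamma=\delta^2/n^3$ with probability $O(1/n)$. Now $S$ is unitary, and the claims follow from the same estimates and Weyl's inequality. ∎

For the rest of the paper, put
$$k=\lceil\nu^{1/(\omega-1)}\rceil,\qquad m=\lceil n/k\rceil .$$
Then $\sqrt n\le k\le n$. Our block size will be $s=\widetilde O(k)$, so $ms=\widetilde O(n)$. It suffices to stay within the *budget*
$$\widetilde O(mn\nu+m^2s^\omega)=\widetilde O(n^2\nu/k+n^2k^{\omega-2})=\widetilde O\big(n^2\nu^{(\omega-2)/(\omega-1)}\big).\tag{4}$$
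Note that $m^3s^2=\widetilde O(mn^2)$ is within the budget.

## 3. Random probes that can be applied quickly

We need random $n\times s$ matrices that can be applied in $\widetilde O(n)$ operations and whose Krylov matrices are not too ill-conditioned. The bounds in [10, 12] were developed for symmetric matrices. We give a direct argument that covers nonnormal ones. Its use of sparse monomials follows the Shpilka–Volkovich generator from polynomial identity testing.

Let $h=\lceil\log_2n\rceil$ and $N=2^h$. A *layer* on bit $b$ is a linear map of $\mathbb C^N$ of the form
$$x\mapsto(\theta_ix_i+\theta_i'x_{i\oplus2^b})_{0\le i<N}.$$
A *stage* is a product of layers on bits $0,1,\dots,h-1,\dots,1,0$. Let $G(\theta)$ be the top left $n\times k$ corner of a product of $4h+5$ stages, with all parameters free.

This product has $\tau=O(\log^2n)$ layers and $T=2N\tau$ parameters. The entries of $G(\theta)$ are homogeneous of degree $\tau$. On the closed unit polydisc, $\|G(\theta)\|\le2^\tau$.

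**Lemma 3.** Every $n\times k$ matrix with at most $n$ nonzero entries, each of modulus at most 1, equals $G(\theta)$ for some $\theta$ in the closed unit polydisc.

*Proof.* A stage can realize any permutation [3], or any single layer. Call an $N\times N$ zero-one matrix with at most one 1 in each row a *copy matrix*. It makes a prescribed number of copies of each input, at most $N$ in total.

A copy matrix is realized by $2h+2$ stages. In each of $h$ rounds, double the number of copies of each input, stopping at the prescribed number. One stage pairs each wire to be duplicated with an unused wire, and a second stage duplicates. Two final stages put the copies in place and zero the other wires.

The given matrix, padded with zeros, equals $C_1^TDC_2$, where $C_1,C_2$ are copy matrices and the diagonal $D$ lists its nonzero entries. The transpose of a stage is a stage, so $4h+5$ stages suffice. ∎

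Enlarging $\Gamma$ only strengthens the conclusion of Proposition 2, so assume $\Gamma\ge T^{18\tau}$. Put
$$R=\lceil32\ln\Gamma\rceil,\qquad s=kR,\qquad\Delta=\Gamma^{17(h+1)}.$$
Then $\log\Delta=\widetilde O(1)$. Let $V=[G_1,\dots,G_R]$, where the $G_j$ are independent copies of $G(\theta)$ with $\theta$ uniform on the unit torus. Let $U$ be an independent copy of $V$. These matrices and their transposes can be applied to a vector in $\widetilde O(n)$ operations.

Write $K_d(B,V)=[V,BV,\dots,B^{d-1}V]$. Since $\|B\|\le9$, we always have
$$\|K_d(B,V)\|\le\sqrt{dR}\;9^{d-1}2^\tau\le\Gamma^d .$$

**Lemma 4.** Let $Z$ be a fixed $r\times n$ matrix with $r\le\min(n,dk)$. With probability at least $1-\Gamma^{-4}$,
$$\sigma_r(ZK_d(B,V))\ge\Delta^{-d}\sigma_r(Z).$$
The same holds with $(B^T,U)$ in place of $(B,V)$.

*Proof.* We may assume that $Z$ has orthonormal rows. We use only the norm and gap bounds, which also hold for $B^T=S^{-T}\operatorname{diag}(\lambda_i)S^T$.

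Choose integers $0\le d_1,\dots,d_k\le d$ with sum $r$. For an $n\times k$ matrix $G$ with columns $g_c$, let
$$\varphi(G)=\det\big[\,ZB^jg_c:\ 1\le c\le k,\ 0\le j<d_c\,\big].$$
This is a homogeneous polynomial of degree $r$ in the entries of $G$.

*Step 1: a dense witness.* Since $\sigma_r(ZS)\ge1/\Gamma$, the Cauchy–Binet formula gives a set $\mathcal I$ of $r$ columns with $|\det(ZS_{\mathcal I})|\ge\Gamma^{-r}n^{-r/2}$. Partition $\mathcal I$ into sets $\mathcal I_c$ of size $d_c$, and set $g_c=(n\Gamma)^{-1}\sum_{i\in\mathcal I_c}v_i$. The entries of $G$ have modulus at most 1.

The matrix defining $\varphi(G)$ is $(n\Gamma)^{-1}ZS_{\mathcal I}$ times a block diagonal matrix with Vandermonde blocks. Hence
$$|\varphi(G)|\ge\Gamma^{-r}n^{-r/2}(n\Gamma)^{-r}\Gamma^{-r(d-1)/2}\ge\Gamma^{-4rd}.$$

*Step 2: a sparse witness.* The polynomial $\varphi$ has at most $(nk)^r\le\Gamma^{2r}$ monomials, so one has a coefficient of modulus at least $\Gamma^{-6rd}$. This monomial involves at most $r\le n$ variables. Set all other variables to zero. By Cauchy's estimate, $|\varphi|\ge\Gamma^{-6rd}$ for some unimodular values of the remaining ones.

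By Lemma 3, the polynomial $p(\theta)=\varphi(G(\theta))$ therefore has maximum modulus $p_*\ge\Gamma^{-6rd}$ on the polydisc. Let $\theta_*$ be a maximizer.

*Step 3: a random point.* By homogeneity, $|p(\theta_*/T)|=T^{-r\tau}p_*$. The Poisson kernel of the polydisc at $\theta_*/T$ is at least $\big(\frac{T-1}{T+1}\big)^T\ge1/9$. The function $\log(p_*/|p|)$ is nonnegative and superharmonic in each variable. So, for uniform $\theta$ on the torus,
$$\mathbb E\log(p_*/|p(\theta)|)\le9r\tau\log T.$$
By Markov's inequality, with probability at least $1/2$,
$$|p(\theta)|\ge T^{-18r\tau}p_*\ge\Gamma^{-7rd}.$$

Suppose this happens, and put $\eta=\Gamma^{-15d}$. If $b$ singular values of the matrix defining $\varphi$ are below $\eta$, then $\Gamma^{-7rd}\le\eta^b\Gamma^{d(r-b)}$, so $b\le r/2$. Adding columns cannot decrease singular values. Thus at most $r/2$ of the $r$ singular values of $ZK_d(B,G(\theta))$ are below $\eta$.

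*Step 4: halving.* Keep a space $\mathcal X$ of row vectors, initially the row space of $Z$. In round $j$, consider the quadratic form $\|xK_d(B,G_j)\|^2$ on $\mathcal X$. Let $\mathcal X'$ be the span of its eigenvectors with eigenvalue below $\eta^2$. If $\dim\mathcal X'\le\frac12\dim\mathcal X$, call the round successful and replace $\mathcal X$ by $\mathcal X'$.

Steps 1–3, applied to an orthonormal basis of $\mathcal X$, show that each round succeeds with conditional probability at least $1/2$. By Hoeffding's inequality, at least $R/4\ge h+1$ rounds succeed, except with probability $e^{-R/8}\le\Gamma^{-4}$. After at most $h+1$ successes, $\mathcal X=0$.

Work backwards through these successes. The last one gives the lower bound $\eta$ on its space. For an earlier success in round $j$, suppose the later blocks $K'$ satisfy $\|xK'\|\ge\eta'\|x\|$ on $\mathcal X'$, with $\eta'\le1$. Write a unit vector $x\in\mathcal X$ as $x_1+x_2$, with $x_1\perp\mathcal X'$ and $x_2\in\mathcal X'$.

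* If $\|x_1\|\ge\eta'/(4\Gamma^d)$, then $\|xK_d(B,G_j)\|\ge\eta\eta'/(4\Gamma^d)$.
* Otherwise, $\|xK'\|\ge\frac34\eta'-\frac14\eta'=\eta'/2$.

So each success multiplies the lower bound by at least $\eta/(4\Gamma^d)\ge\Gamma^{-17d}$. The final bound is at least $\Delta^{-d}$. ∎

## 4. Evaluating the secular function at many points

This section uses $\widetilde O(m)$-bit numbers, so an arithmetic operation costs $\widetilde O(m)$ bit operations.

Rounding errors in Lemma 5 are analyzed explicitly. The rest of the section consists of a bounded number of phases. Each phase is a batch of products or inversions whose operands and results have norm $2^{\widetilde O(m)}$, or a linear recurrence of length $\widetilde O(m)$ with coefficients of norm $2^{\widetilde O(1)}$. Each magnifies errors by at most $2^{\widetilde O(m)}$, so $\widetilde O(m)$ guard bits suffice.

### 4.1 A block Toeplitz solver

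The following is the Morf and Bitmead–Anderson recursion, in the Cauchy-like form due to Gohberg–Kailath–Olshevsky and Cardinal. Compare also [12]. We include a proof because the linear dependence on $L$ is essential.

**Lemma 5.** Let $\mathcal T$ be block Toeplitz, with $m\times m$ blocks of size $p\times p$, and let $Y$ be $mp\times p$. Suppose $\|\mathcal T\|,\|Y\|\le2^L$ and $\mathcal T+\mathcal T^*\succeq2^{-L}I$, where $L\ge m+\log p$. Then $\mathcal T^{-1}Y$ can be computed to error $2^{-L}$ in $(mp^\omega+m^2p^2)L\operatorname{polylog}(pL)$ bit operations.

*Proof.* Let $E=\operatorname{diag}(2^{-j}I_p)_{0\le j<m}$ and $\mathcal T'=E\mathcal TE$. Let $Z$ be the cyclic block down-shift. Then $4\mathcal T'-Z\mathcal T'Z^*$ vanishes outside its first block row and column, so it has an explicit factorization of inner dimension $2p$.

Multiply on the left by $Z^*$, and conjugate by the unitary block Fourier matrix that diagonalizes $Z^*$. This takes $\mathcal T'$ to a matrix $M$ satisfying
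$$4\Omega M-M\Omega=GH,\qquad\Omega=\operatorname{diag}(\zeta^jI_p),\quad\zeta=e^{2\pi i/m},$$
where $G$ has $2p$ columns. The Hermitian part of $M$ is at least $2^{-O(L)}I$. With $\widehat G=M^{-1}G$ and $\widehat H=HM^{-1}$, the blocks of $M$ and $M^{-1}$ are
$$M_{ij}=\frac{G_iH_j}{4\zeta^i-\zeta^j},\qquad(M^{-1})_{ij}=\frac{\widehat G_i\widehat H_j}{4\zeta^j-\zeta^i}.\tag{5}$$
All denominators have modulus between 3 and 5.

A matrix of the form (5) can be multiplied by $O(p)$ columns or rows in $O(mp^\omega+m^2p^2)$ operations, since $(MY)_i=G_i\sum_j(H_jY_j)/(4\zeta^i-\zeta^j)$. So it suffices to compute $(\widehat G,\widehat H)$ from $(G,H)$.

A single block is inverted by (F1). Otherwise, split the block indices into two halves, and recursively compute $\widehat G_1=M_{11}^{-1}G_1$ and $\widehat H_1=H_1M_{11}^{-1}$. Put
$$P_l=\big(-M_{21}M_{11}^{-1},\ I\big),\qquad P_r=\begin{pmatrix}-M_{11}^{-1}M_{12}\\I\end{pmatrix}.$$
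The Schur complement $M'=P_lMP_r$ satisfies $4\Omega_2M'-M'\Omega_2=(P_lG)(HP_r)$. Recurse on this pair to obtain $(\widehat G',\widehat H')$. Since $M^{-1}=\operatorname{diag}(M_{11}^{-1},0)+P_rM'^{-1}P_l$,
$$\widehat G=\begin{pmatrix}\widehat G_1\\0\end{pmatrix}+P_r\widehat G',\qquad\widehat H=(\widehat H_1,\,0)+\widehat H'P_l .$$
Each call uses $O(1)$ products of the form (5). The total is $O(mp^\omega\log(2m)+m^2p^2)$ operations.

It remains to bound the precision. In the exact recursion, the data at each node are obtained from $\left(\begin{smallmatrix}M&G\\H&0\end{smallmatrix}\right)$ by eliminating one leading principal block of $M$ and taking submatrices. Principal submatrices and Schur complements inherit the lower bound on the Hermitian part. So all exact data and inverses have norm $2^{O(L)}$, uniformly over the nodes.

A perturbed pair $(G,H)$ still defines a matrix by (5), and all the identities above hold for it. Hence there is $\kappa=2^{O(L)}$, $\kappa\ge2$, such that the following maps are $\kappa$-Lipschitz within distance $1/\kappa$ of the exact data: each node's exact input-output map, the formula for its second child's input, and the formula assembling its output.

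Evaluate each formula and each base case to error $u$. Let $e_j$ bound the error of a call of height $j$, measured against the exact answer *for the input it actually receives*. The second child's input has error at most $\kappa e_{j-1}+u$. Its output therefore has error at most $\kappa(\kappa e_{j-1}+u)+e_{j-1}$. Assembling gives
$$e_j\le\kappa^5\max(e_{j-1},u),\qquad\text{so}\qquad e_j\le\kappa^{5j}u .$$
If a call's input is at distance $d$ from the exact data, its children's inputs are at distance at most $2\kappa^2d+\kappa e_{j-1}+u$. The depth is $O(\log 2m)$. Thus $u=\kappa^{-C\log(2m)}$, for a large constant $C$, keeps every call in its Lipschitz neighbourhood and gives the required accuracy. This takes $O(L\log 2m)$ bits. ∎

### 4.2 An annihilating polynomial

Put $K=K_m(B,V)$ and $\mathcal O=K_m(B^T,U)^T$. By Lemma 4, with probability at least $1-2\Gamma^{-4}$,
$$\sigma_n(K),\ \sigma_n(\mathcal O)\ge\Delta^{-m}.\tag{6}$$
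Assume (6) from now on. Call $z$ *admissible* if $2\le|z|\le12$ and $|z-\lambda_i|\ge1/\Delta$ for all $i$. For such $z$, we have $\|(z-B)^{-1}\|\le\Gamma^2\Delta$.

Let $\Phi=K^+B^mV$, with $s\times s$ blocks $\Phi_0,\dots,\Phi_{m-1}$. Define
$$P(x)=\sum_{j=0}^mP_jx^j=x^mI-\sum_{j<m}x^j\Phi_j .$$
Since $K$ is surjective, $K\Phi=B^mV$. That is,
$$\sum_jB^jVP_j=0.\tag{7}$$

The polynomial $\det P$ has $ms-n$ roots besides the $\lambda_i$. The next proof shows that the minimum-norm choice of $\Phi$ confines them to the unit disc. This is why we shifted the spectrum by 7.

**Lemma 6.** For every admissible $z$, $\|P(z)^{-1}\|\le\Delta^{O(m)}$. For any $L=\widetilde O(m)$, the coefficients of $P$ can be computed to error $2^{-L}$ within the budget.

*Proof.* Let $C$ be the block companion matrix, defined by $(Cy)_j=y_{j-1}+\Phi_jy_{m-1}$ with $y_{-1}=0$. Then $KC=BK$, so $\ker K$ is invariant under $C$.

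The range of $\Phi$ is orthogonal to $\ker K$. So, for $y\in\ker K$, the vector $Cy$ is the orthogonal projection of $(0,y_0,\dots,y_{m-2})$ onto $\ker K$. Thus $C$ is a contraction on $\ker K$. As $|z|\ge2$, the restriction of $z-C$ to $\ker K$ has an inverse of norm at most 1.

Given $w$, put $y'=K^+(z-B)^{-1}Kw$. Then $w-(z-C)y'\in\ker K$, and we can correct $y'$ inside $\ker K$ to solve $(z-C)y=w$. The norms of $K$, $K^+$, $C$ and $(z-B)^{-1}$ are all $\Delta^{O(m)}$. Hence $\|(z-C)^{-1}\|\le\Delta^{O(m)}$.

Now take $w=(w_0,0,\dots,0)$. Multiplying block equation $j$ by $z^j$ and summing gives $P(z)y_{m-1}=w_0$. So $P(z)^{-1}$ is a block of $(z-C)^{-1}$, which proves the first claim.

To compute $\Phi$, form the moments $U^TB^jV$ for $j<2m$. This takes $\widetilde O(ms\nu)$ operations, or $\widetilde O(mn\nu)$ bit operations. The moments are the blocks of $\mathcal H=\mathcal OK$ and of $Y=\mathcal OB^mV$. Since $\mathcal O$ is injective and $K$ is surjective,
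$$\mathcal H^+Y=K^+\mathcal O^+\mathcal OB^mV=\Phi.$$

The least nonzero singular value of $\mathcal H$ is at least $\Delta^{-2m}$. By (3), it suffices to compute $\mathcal H^{(\alpha)}Y$ for a suitable $\alpha=2^{-\widetilde O(m)}$. Reversing the block rows of $\mathcal H$ and $Y$ leaves this product unchanged and makes $\mathcal H$ block Toeplitz. After its two groups of blocks are interleaved, the matrix (1) is then block Toeplitz, with blocks of size $2s$ and Hermitian part $\alpha I$. Lemma 5 solves the system in $\widetilde O(m^2s^\omega+m^3s^2)$ bit operations. ∎

### 4.3 Batched evaluation

Relation (7) yields $(z-B)^{-1}VP(z)$ by Horner's rule. Removing the factor $P(z)$ separately at $m$ points would cost about $m^3s^\omega\ge n^\omega$ bit operations. We instead remove it at all points at once, by interpolation.

**Lemma 7.** Let $z_1,\dots,z_p$ be admissible, with $p=\widetilde O(m)$. All the $n\times s$ matrices $(z_l-B)^{-1}V$ can be computed, to any error $2^{-\widetilde O(1)}$, within the budget.

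*Proof.* For admissible $z,z'$, the resolvent identity gives
$$\|(z-B)^{-1}V-(z'-B)^{-1}V\|\le\Delta^3|z-z'|.$$
So we may merge very close points and assume that all pairwise distances are at least $2^{-\widetilde O(1)}$. The Lagrange basis polynomials $L_l$ for these points then have coefficients of size $2^{\widetilde O(m)}$. Define
$$Q(x)=P(x)\sum_{l=1}^pL_l(x)P(z_l)^{-1}=\sum_{j=0}^eQ_jx^j,\qquad e=m+p-1.$$
Then $Q(z_l)=I$ for every $l$. Since $Q$ is a right multiple of $P$, relation (7) gives $\sum_jB^jVQ_j=0$.

By Lemma 6, the coefficients of $Q$ have norm $2^{\widetilde O(m)}$. Computing them takes $\widetilde O(ms^\omega+m^2s^2)$ operations. We evaluate and invert each $P(z_l)$, form the sum, and multiply the two polynomials by evaluation and interpolation at roots of unity.

Now compute
$$Y_e=0,\qquad Y_{j-1}=BY_j+VQ_j\quad(j=e,\dots,0).$$
Since $V$ can be applied quickly, this takes $\widetilde O(ms\nu)$ operations. The last term is $Y_{-1}=\sum_jB^jVQ_j=0$. Therefore $Y(x)=\sum_{j=0}^{e-1}Y_jx^j$ satisfies
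$$(x-B)Y(x)=VQ(x),\qquad\text{and so}\qquad Y(z_l)=(z_l-B)^{-1}V .$$
Finally, evaluate the $ns$ entries of $Y(x)$ at all the points by (F3). This takes $\widetilde O(nsm^2)=\widetilde O(mn^2)$ bit operations. ∎

## 5. Separating near poles from far poles

This section uses only $\widetilde O(1)$-bit numbers. Put
$$\mu=\Delta^{-a},\qquad q=\lceil\log_2(4\Delta^3\mu^{-5})\rceil,$$
where $a$ is a large absolute constant, fixed at the end. We write $O_\Delta(x)$ for a quantity of norm at most $\Delta^cx$, where $c$ is an absolute constant **independent of $a$**.

### 5.1 Squares and filters

Choose $t$ uniformly in the unit square of $\mathbb C$, and choose $\xi$ uniformly in $[0,1]$. The root squares are the 25 unit squares tiling $t+([4,9]\times[-3,2])$. They cover the spectrum. We consider the roots and their dyadic subsquares of side at least $1/(8\Gamma)$, which form $O(\log\Gamma)$ levels.

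For a square with centre $z_0$ and side $\rho$, put $u=(\lambda-z_0)/\rho$ and
$$f(\lambda)=\frac1{1-u^q},\qquad g(\lambda)=\frac1{1+u^q},\qquad\psi(\lambda)=(\lambda-\xi)g(\lambda).$$
The *nodes* of the square are the points $z_\zeta=z_0+\rho\zeta$ with $\zeta^{2q}=1$. Partial fractions give
$$f(\lambda)=\frac1q\sum_{\zeta^q=1}\frac{\rho\zeta}{z_\zeta-\lambda},\qquad g(\lambda)=\frac1q\sum_{\zeta^q=-1}\frac{\rho\zeta}{z_\zeta-\lambda},\qquad fg=\frac{f+g}2.\tag{8}$$
So the values of $(z-B)^{-1}V$ at the nodes give the two $n\times s$ matrices
$$M=f(B)V,\qquad M_1=(f\psi)(B)V=\tfrac12(B-\xi)\big(f(B)+g(B)\big)V.$$

Write $f_i,g_i,\psi_i$ for the values at $\lambda_i$, and put
$$\mathcal I=\{i:|f_i|\ge\mu^5\},\qquad\mathcal J=\{i:|f_i|\ge\mu\}.$$
Call $\lambda_i$ *near* the square if $|\lambda_i-z_0|<2\rho$. Otherwise $|f_i|\le2^{1-q}<\mu^5$, so $i\notin\mathcal I$. An eigenvalue is near at most 25 squares of each level. Hence only $O(n\log\Gamma)$ squares have $\mathcal I\ne\emptyset$.

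Since $1/f+1/g=2$, we have
$$|f_i|<\mu\ \Rightarrow\ |g_i|\le2\mu,\qquad\qquad|g_i|\ge\tfrac1{18}\ \Rightarrow\ |f_i|\ge\tfrac1{20}.\tag{9}$$
Also $4\le|\lambda_i-\xi|\le9$. Let $F=S^{-1}V$, and let $F_{\mathcal I}$ denote its rows indexed by $\mathcal I$.

**Lemma 8.** With probability $1-O(1/n)$, every square satisfies the following.

* (a) Its nodes are admissible. In particular $|f_i|,|g_i|\le\Delta$, by (8).
* (b) If $\mathcal I\neq\emptyset$, let $\mathcal I'$ consist of its first $\min(k,|\mathcal I|)$ elements. Then $\sigma_{|\mathcal I'|}(F_{\mathcal I'})\ge1/(\Gamma\Delta)$.
* (c) If $|g_i|\ge1/18$ and $j\ne i$, then $|\psi_i-\psi_j|\ge1/\Delta$.

*Proof.* (a) All nodes have modulus between 3 and 12. The nodes of one level lie in $2q$ translates of the lattice $t+\rho\mathbb Z[i]$. A fixed eigenvalue is within $1/\Delta$ of one such translate with probability at most $\pi/(\Delta\rho)^2=O(\Gamma^2/\Delta^2)$. Take a union bound over the $O(nq\log\Gamma)$ cases.

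(b) Condition on $t$. Apply Lemma 4, with $d=1$, to the rows $\mathcal I'$ of $S^{-1}$. Take a union bound over the $O(n\log\Gamma)$ relevant squares.

(c) Condition on $t$. Write
$$\psi_i-\psi_j=g_i(\lambda_i-\lambda_j)+(\lambda_j-\xi)\beta,\qquad\beta=g_i-g_j.$$
The first term has modulus at least $1/(18\Gamma)$. If $|\beta|\le1/(324\Gamma)$, the sum has modulus at least $1/(36\Gamma)\ge1/\Delta$. Otherwise its modulus is below $1/\Delta$ with probability at most $648\Gamma/\Delta$ over $\xi$. By (9), only squares with $\mathcal I\neq\emptyset$ matter, so there are $O(n^3\log\Gamma)$ cases. ∎

Assume these events from now on.

### 5.2 Building the tree

Put $\vartheta=\mu^5\Delta^{-2}$. For each visited square, compute $\sigma_k(M)$ to error $\vartheta/8$, by applying (F2) to $M^*M$. If the estimate exceeds $\vartheta/2$, split the square into four. Otherwise declare it a leaf.

**Lemma 9.** Every leaf has $|\mathcal I|<k$. The tree has $O(m)$ squares per level, and all of them have side at least $1/(8\Gamma)$.

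*Proof.* Suppose $|\mathcal I|\ge k$. The rows $\mathcal I'$ of $S^{-1}M$ form the matrix $\operatorname{diag}(f_i)_{i\in\mathcal I'}F_{\mathcal I'}$. By Lemma 8(b), $\sigma_k(M)\ge\mu^5/(\Gamma^2\Delta)\ge\vartheta$. So the square is split.

Suppose instead that fewer than $k$ eigenvalues are near the square. Dropping the far terms from $M=S\operatorname{diag}(f_i)F$ leaves a matrix of rank below $k$. So $\sigma_k(M)\le2^{1-q}\Gamma^3\le\vartheta/4$, and the square is a leaf.

Thus a split square has at least $k\ge2$ near eigenvalues. At most $25n/k$ squares of each level are split. The gap bound forces $4\rho\ge1/\Gamma$ for a split square, so its children have side at least $1/(8\Gamma)$. ∎

### 5.3 Solving a leaf

At a leaf, form the $s\times s$ matrix
$$W=M^{(\mu^2)}M_1$$
to error $\mu$, and diagonalize it to backward error $\mu$ by (F2). For each computed eigenpair $(w,y)$ with $\|y\|=1$ and $|w|\ge1$, report the vector $x=M_1y/\|M_1y\|$ and the number $x^*Bx$.

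**Lemma 10.** If $a$ is large enough, each reported pair is within $O_\Delta(\mu)$ of some $(v_i,\lambda_i)$, up to the phase of $v_i$. Every eigenpair whose eigenvalue lies in the leaf is reported to this accuracy.

*Proof.* We first show that $W$ is close to a matrix with well-conditioned eigenvectors, whose eigenvalues are the $\psi_i$ for $i\in\mathcal J$ together with zeros.

Let $f_{\mathcal I},\psi_{\mathcal I}$ denote the diagonal matrices of the corresponding values, and let $S_{\mathcal I}$ denote the corresponding columns of $S$. Put
$$M^\circ=S_{\mathcal I}f_{\mathcal I}F_{\mathcal I},\qquad M_1^\circ=S_{\mathcal I}f_{\mathcal I}\psi_{\mathcal I}F_{\mathcal I}.$$
These have norm $O_\Delta(1)$, and they differ from $M$ and $M_1$ by $O_\Delta(\mu^5)$.

Since $|\mathcal I|<k$, Lemma 8(b) gives $F_{\mathcal I}F_{\mathcal I}^+=I$ and $F_{\mathcal I}^+=O_\Delta(1)$. Hence $M_1^\circ=M^\circ F_{\mathcal I}^+\psi_{\mathcal I}F_{\mathcal I}$. Put $\Pi=(M^\circ)^{(\mu^2)}M^\circ$. By (2),
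$$W=\Pi F_{\mathcal I}^+\psi_{\mathcal I}F_{\mathcal I}+O_\Delta(\mu).$$

By (3), $\|\Pi\|\le1$ and $\|M^\circ(I-\Pi)\|\le\mu^2$. Multiply the latter matrix by the rows $\mathcal J$ of $S^{-1}$, and use $|f_i|\ge\mu$ on $\mathcal J$. This gives
$$F_{\mathcal J}(I-\Pi)=O_\Delta(\mu).$$

Let $Z_0$ consist of the columns $\mathcal J$ of $\Pi F_{\mathcal I}^+$. Then $Z_0=O_\Delta(1)$ and $F_{\mathcal J}Z_0=I+O_\Delta(\mu)$. So $Z=Z_0(F_{\mathcal J}Z_0)^{-1}$ satisfies $Z=Z_0+O_\Delta(\mu)$ and $F_{\mathcal J}Z=I$. By (9), $|\psi_i|\le18\mu$ for $i\notin\mathcal J$. Therefore
$$W=Z\psi_{\mathcal J}F_{\mathcal J}+O_\Delta(\mu).$$

Let the columns of $Z_\perp$ be an orthonormal basis of $\ker F_{\mathcal J}$. The matrices
$$\Sigma=(Z,\ Z_\perp),\qquad\Sigma^{-1}=\begin{pmatrix}F_{\mathcal J}\\Z_\perp^*(I-ZF_{\mathcal J})\end{pmatrix}$$
are inverse to each other, and both are $O_\Delta(1)$. We obtain
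$$\Sigma^{-1}W\Sigma=\operatorname{diag}(\psi_{\mathcal J},0)+O_\Delta(\mu).\tag{10}$$
This also holds when $\mathcal J$ is empty, with $\Sigma=I$.

*Every report is correct.* Let $(w,y)$ be a computed pair with $|w|\ge1$. By (10),
$$\big(\operatorname{diag}(\psi_{\mathcal J},0)-w\big)\Sigma^{-1}y=O_\Delta(\mu),\qquad\|\Sigma^{-1}y\|\ge1/\|\Sigma\| .$$
So $w=\psi_i+O_\Delta(\mu)$ for some $i\in\mathcal J$ with $|\psi_i|\ge1/2$. Then $|g_i|\ge1/18$. By Lemma 8(c), all other diagonal entries in (10) are at distance at least $1/\Delta$ from $\psi_i$. It follows that
$$\Sigma^{-1}y=\gamma e_i+O_\Delta(\mu),\qquad\text{with }1/\gamma=O_\Delta(1).$$
The top block of this equation is $F_{\mathcal J}y=\gamma e_i+O_\Delta(\mu)$. Hence
$$M_1y=S_{\mathcal J}f_{\mathcal J}\psi_{\mathcal J}F_{\mathcal J}y+O_\Delta(\mu)=\gamma f_i\psi_iv_i+O_\Delta(\mu).$$
By (9), $|f_i\psi_i|\ge1/40$. So $x=v_i+O_\Delta(\mu)$ up to phase, and $x^*Bx=\lambda_i+O_\Delta(\mu)$.

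*Nothing is missed.* Suppose $\lambda_i$ lies in the leaf. Then $|u|\le1/\sqrt2$, so $|f_i|,|g_i|\ge4/5$. Thus $i\in\mathcal J$ and $|\psi_i|>3$. By Lemma 8(c), $\psi_i$ is at distance at least $1/\Delta$ from the other diagonal entries in (10).

The computed eigenvalues are the exact spectrum of a matrix within $2\mu$ of $W$. By (10) and Gershgorin's theorem for an isolated disc, one of them equals $\psi_i+O_\Delta(\mu)$. It passes the test $|w|\ge1$, and the previous argument shows that it yields $(v_i,\lambda_i)$. ∎

### 5.4 Proof of Proposition 2

Fix $a$ so large that Lemma 10 holds and its errors are at most $\Gamma^{-10}$. Compute $P$ by Lemma 6. Build the tree level by level, and solve each leaf.

The leaves cover the spectrum, so every eigenpair is reported. Two reports describe the same eigenpair exactly when their eigenvalue estimates differ by less than $1/(2\Gamma)$. Keep one report for each eigenpair.

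Each level has $O(mq)=\widetilde O(m)$ nodes, so it needs one call to Lemma 7. There are $O(\log\Gamma)$ levels.

The remaining work for one square uses $\widetilde O(1)$-bit numbers. It consists of forming the sums (8), $O(m)$ products of $s\times s$ matrices, $O(1)$ inversions and diagonalizations of size $s$, and $O(s)$ products of $B$ with a vector. This costs $\widetilde O(ms^\omega+s\nu)$ bit operations. Over all $\widetilde O(m)$ squares, the cost is $\widetilde O(m^2s^\omega+n\nu)$.

There are $\widetilde O(n)$ reports, so removing duplicates costs $\widetilde O(n^2)$. Everything is within the budget (4). The failure probabilities of (6), Lemma 8 and the calls to (F2) add up to $O(1/n)$. This proves Proposition 2, and with it Theorem 1. ∎

## 6. Remarks

The algorithm accesses $A$ only through products with $A$ and $A^T$. So Theorem 1 holds for any matrix for which these products can be computed to $L$ bits in $\widetilde O(\nu L)$ bit operations. Toeplitz and Hankel matrices, and their sums with matrices having $O(n)$ nonzero entries, qualify with $\nu=n$.

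Two limitations remain. For non-Hermitian inputs, the bound on $\kappa(X)$ inherited from (F4) is quasi-polynomial, whereas the dense algorithm [2] gives a polynomial bound. Also, the running time does not reach the $\widetilde O(n\nu)$ that Kelner [8] obtains for a single linear system. Whether a full diagonalization is possible in that time is left open.

## References

1. J. Alman, R. Duan, V. Vassilevska Williams, Y. Xu, Z. Xu, R. Zhou. More asymmetry yields faster matrix multiplication. SODA 2025.
2. J. Banks, J. Garza-Vargas, A. Kulkarni, N. Srivastava. Pseudospectral shattering, the sign function, and diagonalization in nearly matrix multiplication time. *Found. Comput. Math.* 23 (2023), 1959–2047.
3. V. E. Beneš. Optimal rearrangeable multistage connecting networks. *Bell System Tech. J.* 43 (1964).
4. M. J. Colbrook. Deterministic regularisation of the nonsymmetric eigenproblem, arXiv:2611.28614; and Schur decomposition with logarithmic precision in cubic time up to logarithmic factors, arXiv:2611.29923.
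5. J.-M. Combes, F. Germinet, A. Klein. Generalized eigenvalue-counting estimates for the Anderson model. *J. Stat. Phys.* 135 (2009).
6. J. Demmel, I. Dumitriu, O. Holtz. Fast linear algebra is stable. *Numer. Math.* 108 (2007).
7. W. Eberly, M. Giesbrecht, P. Giorgi, A. Storjohann, G. Villard. Faster inversion and other black box matrix computations using efficient block projections. ISSAC 2007.
8. J. A. Kelner. Solving linear systems in $\widetilde O(mn\log\frac\kappa\epsilon)$ bit operations. arXiv:2609.38101.
9. A. Kobel, M. Sagraloff. Fast approximate polynomial multipoint evaluation and applications. arXiv:1304.8069.
10. Z. Nie. Matrix anti-concentration inequalities with applications. STOC 2022; arXiv:2111.05553.
11. OpenAI. An upper bound of 9/4 for the matrix multiplication exponent. Preprint, github.com/openai/math, October 2026.
12. R. Peng, S. Vempala. Solving sparse linear systems faster than matrix multiplication. SODA 2021; arXiv:2007.10254.
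13. R. Shah. Hermitian diagonalization in linear precision. SODA 2025.
14. R. Shah, N. Srivastava, E. Zeng. Sparse pseudospectral shattering. arXiv:2411.19926, version of March 2026.
15. A. Sobczyk. Deterministic complexity analysis of Hermitian eigenproblems. ICALP 2025.
16. X. Ye, J. Xia, R. H. Chan, S. Cauley, V. Balakrishnan. A fast contour-integral eigensolver for non-Hermitian matrices. *SIAM J. Matrix Anal. Appl.* 38 (2017).
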